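# Classifying spaces of finite monoids: stable splitting and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classifying space of a monoid of order $m$ is stably a wedge of Moore spaces once the primes below $2m$ are inverted. Conversely, every infinite wedge of simply connected Moore spaces whose homology is computable in linear space is homotopy equivalent to the classifying space of a finite monoid. It follows that contractibility of the classifying space of a finite monoid is undecidable, and that the sets of torsion primes of finite monoids are exactly the recursively enumerable sets of primes. We also show that finite monoids and finite categories have the same simply connected homotopy types. The splitting argument applies to loop spaces of finite complexes, where it answers a question of McGibbon and Wilkerson on reduced powers.

## 1. Introduction

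Which spaces are classifying spaces of finite monoids? Without finiteness, every connected CW complex occurs, by McDuff [McD]. Fiedorowicz [F] conjectured that every finite simply connected complex is homotopy equivalent to $BM$ for a finite monoid $M$. Sweeney [Sw] proved that the class of such spaces $BM$ is closed under suspension. Martinian and Steinberg [MS] realized all finite wedges of simply connected Moore spaces $\mathsf M(A,n)$ with $A$ finitely generated. Ben-Bassat [BB] then proved Fiedorowicz's conjecture, with $M$ aperiodic, by showing that the class is closed under coning off a finite connected complex.

However, a simply connected $BM$ need not be equivalent to a finite complex. Sweeney found examples with $H_n\cong\mathbb Z$, and with $H_n\cong\mathbb Z^{2^{n-2}}$, for all $n\ge2$. In the simply connected case I know of no earlier restriction on $BM$ beyond the size and computability of the bar construction. This paper proves a structure theorem for all finite monoids, together with a nearly matching realization theorem.

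**Theorem A (splitting).** *Let $M$ be a monoid of order $m$. After inverting the primes less than $2m$,*
$$\Sigma^\infty BM\simeq\bigvee_{n\ge2}\Sigma^\infty\mathsf M(H_n(M),n).$$
*In particular, the reduced powers $P^i$, $i\ge1$, vanish on $H^*(M;\mathbb F_p)$ for every odd prime $p\ge2m$.*

One finite set of primes works in all degrees, although $H_*(M)$ can have $p$-torsion for every $p$ (Corollary E). Cyclic groups of prime order show that the bound is optimal up to the factor $2$.

A *description* of a finitely generated abelian group $A$ is a list of integers $m_1,\dots,m_r\ge0$, written in binary, with $A\cong\bigoplus_i\mathbb Z/m_i$. A sequence $(A_n)$ is *computable in linear space* if some deterministic Turing machine, given $n$, prints a description of $A_n$ and halts, using $O(n)$ cells of work tape. The write-only output tape is not counted. Thus the ranks may grow exponentially, and the torsion doubly exponentially.

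**Theorem B (universality).**

1. *If $(A_n)_{n\ge2}$ is computable in linear space, there is a finite aperiodic monoid $M$ with $BM\simeq\bigvee_{n\ge2}\mathsf M(A_n,n)$.*
2. *For every finite monoid $M$, a description of $H_n(M)$ is computable in time $2^{O(n)}$.*

Part (1) involves no localization or stabilization. Part (2) is elementary, and shows how little room is left: a finite monoid whose homology does not satisfy the hypothesis of (1) would prove $\mathrm{LOGSPACE}\ne\mathrm P$. Up to this gap, Theorems A and B determine the stable homotopy types of finite monoids at large primes.

The proof of Theorem B uses the following result. Its special case of finite posets is Fiedorowicz's conjecture.

**Theorem C.** *Let $C$ be a category with finitely many arrows such that $BC$ is simply connected. Then $BC\simeq BM$ for a finite monoid $M$, which can be computed from $C$. If $C$ is aperiodic, so is $M$.*

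McGibbon and Wilkerson [MW] proved that Steenrod operations act trivially on $H^*(\Omega X;\mathbb F_p)$ for almost all $p$ when $X$ is a rationally elliptic finite complex. They asked to what extent this holds for other finite complexes. The Bockstein need not vanish [An2]. Anick [An3] proved that $p$-th powers vanish for large $p$, and Stanton [St] answered the question for a family of moment-angle complexes. The method of Theorem A settles it for all reduced powers.

**Theorem D.** *Let $X$ be a finite simply connected complex of dimension $n$. After inverting the primes $p$ with $2p<n+5$, the spectrum $\Sigma^\infty\Omega X$ is a wedge of Moore spectra. In particular, all $P^i$ with $i\geq1$ vanish on $H^*(\Omega X;\mathbb F_p)$ when $2p\ge n+5$.*

The conclusion fails at $p$ for $X=\Sigma\mathbb{CP}^p$, which has dimension $2p+1$.

**Corollary E.**

1. *No algorithm decides, from the multiplication table of a finite aperiodic monoid $M$, whether $BM$ is contractible. The same holds for being acyclic, and for being homotopy equivalent to a finite complex.*
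2. *A set of primes is the set of torsion primes of $H_*(M)$ for some finite monoid $M$ if and only if it is recursively enumerable.*
3. *A function $f:\{2,3,\dots\}\to\mathbb N$ has the form $f(n)=\operatorname{rank}H_{n^k}(M)$, for some $k\geq1$ and some finite monoid $M$, if and only if the binary expansion of $f(n)$ is computable in space polynomial in $n$, output included.*
4. *If $G$ is a compact Lie group of positive dimension, no iterated suspension of $BG$ is homotopy equivalent to the classifying space of a finite category. This includes $\mathbb{CP}^\infty$ itself.*

Such computational phenomena are known for finitely presented groups [BDM] and for loop spaces [An1]. Here they arise from a finite multiplication table. We do not classify unstable homotopy types, or stable types at small primes.

**Conventions.** A category is *finite* if it has finitely many arrows. It is *aperiodic* if each endomorphism satisfies $f^k=f^{k+1}$ for some $k$. Left and right $RC$-modules are covariant and contravariant functors from $C$ to $R$-modules. A module is *free* if it is a direct sum of representables. We write $H_*(C)=H_*(BC)=\operatorname{Tor}^{\mathbb ZC}_*(\mathbb Z,\mathbb Z)$. Section 2 is independent of Sections 3 and 4.

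## 2. Splitting at large primes

### 2.1. Sorting Moore diagrams

Fix an integer $\ell\ge2$. Put $R=\mathbb Z[1/p:p<\ell]$ and $q=2\ell-3$. In this section all spectra are $R$-local, and $\mathbb S$ is the $R$-local sphere. A spectrum is *$a$-connective* if its homotopy vanishes below degree $a$.

By Serre's theorem, $\pi_i\mathbb S=0$ for $0<i<q$. The cofibre of $\mathbb S\to HR$ is therefore $(q+1)$-connective, and so
$$X\text{ is }a\text{-connective}\quad\Longrightarrow\quad\pi_nX\to H_nX\text{ is onto for }n\le a+q.\tag{2.1}$$

For a small category $\Gamma$, let $\mathcal D=\mathcal D_\Gamma$ be the triangulated homotopy category of $\Gamma$-diagrams of spectra, with objectwise equivalences. For $X\in\mathcal D$, both $\pi_nX$ and $H_nX$ are left $R\Gamma$-modules. The diagram $P_x=\Gamma(x,-)_+\wedge\mathbb S$ has homology $R\Gamma(x,-)$, concentrated in degree $0$, and $[\Sigma^nP_x,X]=\pi_nX(x)$.

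Let $\mathcal D[a,b]$ be the class of $a$-connective diagrams with $H_n=0$ for $n>b$. Put $\mathcal M_n=\mathcal D[n,n]$. For classes $\mathcal A$ and $\mathcal B$, let $\mathcal A*\mathcal B$ consist of the $X$ that lie in a cofibre sequence $A\to X\to B$ with $A\in\mathcal A$ and $B\in\mathcal B$. This operation is associative by the octahedral axiom, and each $\mathcal D[a,b]$ is closed under it.

Call $X$ **sorted** if
$$X\in\mathcal M_b*\mathcal M_{b-1}*\cdots*\mathcal M_a\qquad\text{for some }a\le b.$$

**Lemma 2.1.** *If $\Gamma$ is the trivial category, every sorted object is a wedge of Moore spectra.*

*Proof.* Take a cofibre sequence $Y\to X\to N$ with $N\in\mathcal M_a$ and $Y\in\mathcal M_b*\cdots*\mathcal M_{a+1}$. The Moore spectrum $N$ has $R$-local cells only in dimensions $a$ and $a+1$, while $\Sigma Y$ is $(a+2)$-connective. So $N\to\Sigma Y$ is null and $X\simeq Y\vee N$. Induct. ∎

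**Lemma 2.2.** *Suppose $R\Gamma$ has left global dimension at most $d$, where $d\ge1$. If $a<b$ and $b-a+d\le q$, then*
$$\mathcal D[a,b]\subseteq\mathcal M_b*\mathcal D[a,b-1].$$

*Proof.* Let $X\in\mathcal D[a,b]$. Choose a free resolution
$$0\to F_d\to\cdots\to F_0\to H_bX\to0.$$
One exists because a projective module becomes free after adding a suitable free module. Put $K_0=H_bX$ and $K_{i+1}=\ker(F_i\to K_i)$, so that $K_{d+1}=0$.

We construct maps of $a$-connective diagrams $X=X_0\to X_1\to\cdots\to X_{d+1}$ that are isomorphisms on homology below degree $b$. The only homology of $X_i$ in degrees $\ge b$ will be $K_i$, in degree $b+i$.

Suppose $X_i$ is given, with $i\le d$. Since $b+i\le a+q$, statement (2.1) lets us lift $F_i\to K_i$ to $\pi_{b+i}X_i$. Realize this lift by a map from a wedge of diagrams $\Sigma^{b+i}P_x$, and let $X_{i+1}$ be its cofibre. The long exact homology sequence gives the required properties.

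Now $X_{d+1}\in\mathcal D[a,b-1]$. The fibre of $X\to X_{d+1}$ is bounded below and has homology only in degree $b$. By the Hurewicz theorem it lies in $\mathcal M_b$. ∎

**Proposition 2.3.** *Let $\Gamma$ and $d$ be as in Lemma 2.2. Let $\Phi:\mathcal D_{\Gamma'}\to\mathcal D_\Gamma$ be an exact functor with $\Phi(\mathcal M_0)\subseteq\mathcal D[0,c]$, where $c\ge1$ and $c+d\le q$. Then $\Phi$ preserves sorted objects.*

*Proof.* Put $\mathcal E_n=\mathcal D[n,n+c]$. The functor $\Phi$ sends a sorted object into some $\mathcal E_b*\cdots*\mathcal E_a$. Lemma 2.2 gives
$$\mathcal E_n*\mathcal E_{n-1}\subseteq\mathcal M_{n+c}*\mathcal D[n,n+c-1]*\mathcal E_{n-1}\subseteq\mathcal M_{n+c}*\mathcal E_{n-1}.$$
Applying this from left to right, we obtain
$$\mathcal E_b*\cdots*\mathcal E_a\subseteq\mathcal M_{b+c}*\cdots*\mathcal M_{a+c+1}*\mathcal E_a.$$
Finally, $\mathcal E_a\subseteq\mathcal M_{a+c}*\cdots*\mathcal M_a$ by repeated use of Lemma 2.2. ∎

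The hypothesis does not involve $b-a$. We can therefore iterate such a functor indefinitely without inverting more primes.

### 2.2. Proof of Theorem A

Assume $m=|M|\ge2$, and take $\ell=2m$, so that $q=4m-3$. The ring $RM$ may have infinite global dimension. Following an idea of Auslander for Artin algebras [Au], we embed $M$ in a category of finite global dimension.

Let $\Gamma$ be a skeleton of the category of cyclic right $M$-sets, that is, quotients of $M$, with all equivariant maps. Let $e$ be the object $M$. Then $\Gamma(e,e)=M$. The next lemma uses the standard argument for quasi-hereditary algebras; compare [MS, §5].

**Lemma 2.4.** *Every left or right $R\Gamma$-module with $R$-free values has projective dimension at most $2m-2$. Hence $R\Gamma$ has global dimension at most $2m-1$.*

*Proof.* An automorphism of $z\in\Gamma$ is determined by its value on a generator. So $G_z=\operatorname{Aut}(z)$ has order at most $m$, and this order is invertible in $R$. Every arrow of $\Gamma$ factors as a surjection onto some $z$ followed by an injection. The object $z$ is unique, and the factorization is unique up to $G_z$.

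Let $\Delta_z$ be $R\Gamma(z,-)$ modulo the noninjective maps. Let $\nabla_z$ be $R\Gamma(-,z)$ modulo the nonsurjective maps. Filter the bimodule $R\Gamma(-,-)$ by the cardinality of the image. Its $k$-th layer is
$$\bigoplus_{|z|=k}\Delta_z\otimes_{RG_z}\nabla_z.$$
By averaging over $G_z$, each term is a direct summand of $\Delta_z\otimes_R\nabla_z$.

In particular, the kernel of $R\Gamma(z,-)\to\Delta_z$ is filtered by summands of direct sums of modules $\Delta_w$ with $|w|<|z|$. By induction, $\operatorname{pd}\Delta_z\le|z|-1$. In the same way, $\operatorname{pd}\nabla_z\le|z|-1$.

These modules have $R$-free values, so we may tensor their resolutions over $R$. It follows that the bimodule $R\Gamma$ has a projective resolution of length $2m-2$. This resolution splits as a complex of one-sided modules. Tensoring it over $R\Gamma$ with a module that has $R$-free values therefore gives a projective resolution of that module.

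For the last assertion, first syzygies have $R$-free values because $R$ is a principal ideal domain. ∎

Let $I(x,y)\subseteq\Gamma(x,y)$ be the set of arrows that factor through $e$. Using the two-sided bar construction, define
$$(\Phi X)(y)=I(-,y)_+\wedge^h_\Gamma X,\qquad\Psi X=\operatorname{hocolim}_\Gamma X.$$
Both functors preserve homotopy colimits and connectivity. For $X\in\mathcal M_0$,
$$H_n(\Phi X)(y)=\operatorname{Tor}^{R\Gamma}_n(RI(-,y),H_0X),\qquad H_n\Psi X=\operatorname{Tor}^{R\Gamma}_n(R,H_0X).$$
These groups vanish for $n>2m-2$. So Proposition 2.3 applies to both functors, with $c=2m-2$ and $d=2m-1$. The constant diagram $\mathbb S$ is sorted. By Lemma 2.1, every spectrum
$$Z_k=\Psi\Phi^k\mathbb S$$
is a wedge of Moore spectra.

We claim that the $Z_k$ approximate $\Sigma^\infty_+BM$. Let $L$ be the homotopy left Kan extension of the constant diagram along the full inclusion $M\subseteq\Gamma$. Let $Q$ be the cofibre of $L\to\mathbb S$. Then $\Psi L\simeq\Sigma^\infty_+BM$, the diagram $Q$ is $0$-connective, and $Q(e)\simeq0$.

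The inclusion $I\subseteq\Gamma$ gives a natural map $\Phi X\to X$. It is always an equivalence at $e$, because $I(-,e)=\Gamma(-,e)$. It is an equivalence for $X=P_e$, because $I(e,-)=\Gamma(e,-)$. It is therefore an equivalence for $X=L$, which is a homotopy colimit of copies of $P_e$.

Suppose that $X$ is $k$-connective and $X(e)\simeq0$. Then
$$\pi_k\Phi X=RI\otimes_{R\Gamma}\pi_kX=0.$$
Indeed, every element of $I$ is a composite $gf$ where $f$ has target $e$ and $g\in I(e,-)$, and $gf\otimes u=g\otimes fu=0$. By induction, $\Phi^kQ$ is $k$-connective. We obtain cofibre sequences
$$\Sigma^\infty_+BM\longrightarrow Z_k\longrightarrow\Psi\Phi^kQ$$
whose third term is $k$-connective.

Fix $n$ and take $k\ge n+2$. The first map is an isomorphism on $H_n$. The degree-$n$ Moore summand of $Z_k$ maps trivially to the third term, so it lifts to $\Sigma^\infty_+BM$. The wedge of these lifts over all $n$ is a homology isomorphism of connective spectra, and hence an equivalence.

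It remains to discard the degree-zero summand and to note that $H_1(M;R)=0$. This holds because $H_1(M)$ is a quotient of $M$, and so has order at most $m$. ∎

### 2.3. Proof of Theorem D

Take $\ell=\lceil(n+5)/2\rceil$, so that $q\ge n+2$. We may assume that $X$ is a finite simplicial complex of dimension $n$. Let $\Gamma$ be its face poset. The normalized bar resolution has length $n$, so $R\Gamma$ has global dimension at most $d=n+1$.

For $\sigma<\tau$, let $K_{\sigma\tau}$ be the cofibre of $P_\tau\to P_\sigma$. Each of its values is $\mathbb S$ or $0$. The mapping spectrum $\operatorname{map}(K_{\sigma\tau},F)$ is the fibre of $F(\sigma)\to F(\tau)$. Define an exact functor $\Phi$ by the natural cofibre sequence
$$\bigvee_{\sigma<\tau}K_{\sigma\tau}\wedge\operatorname{map}(K_{\sigma\tau},F)\xrightarrow{\ \mathrm{ev}\ }F\longrightarrow\Phi F.$$
If $F\in\mathcal M_0$, the first term lies in $\mathcal D[-1,0]$, so $\Phi F\in\mathcal D[0,1]$. Fix a vertex $v$. By Proposition 2.3 with $c=1$, every $\Phi^kP_v$ is sorted. Its value $Z_k$ at $v$ is therefore a wedge of Moore spectra.

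Put $F_\infty=\operatorname{hocolim}_k\Phi^kP_v$. Each map $\operatorname{map}(K_{\sigma\tau},F)\to\operatorname{map}(K_{\sigma\tau},\Phi F)$ is null. So $F_\infty$ sends all arrows to equivalences, and is a local system of spectra on $B\Gamma\cong X$.

For any local system $E$ we have $\operatorname{map}(K_{\sigma\tau},E)\simeq0$, and therefore
$$\operatorname{map}(F_\infty,E)\simeq\operatorname{map}(P_v,E)=E(v).$$
Thus $F_\infty$ is the free local system on the point $v$, and
$$\operatorname{hocolim}_kZ_k=F_\infty(v)\simeq\Sigma^\infty_+\Omega X.$$

Each $H_j(\Omega X;R)$ is a finitely presented $R$-module. Its identity map therefore lifts to $H_jZ_k$ for some $k$. Since $Z_k$ is a wedge of Moore spectra, this lift is induced by a map from the degree-$j$ Moore spectrum of $H_j(\Omega X;R)$. The wedge of the resulting maps to $\Sigma^\infty_+\Omega X$ is a homology isomorphism, and hence an equivalence. ∎

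## 3. From finite categories to finite monoids

A category $C$ is **rooted** at an object $z$ if $C(z,z)=\{1\}$, and $C(z,a)$ and $C(a,z)$ are nonempty for every $a$. Every composite $z\to a\to z$ is then the identity.

Choose arrows $i_a:z\to a$ and $r_a:a\to z$. Any $f:a\to b$ satisfies $r_bfi_a=1$, so it equals $i_bi_a^{-1}$ in the fundamental groupoid. Thus rooted categories are simply connected.

**Lemma 3.1.** *If $C$ is finite and rooted, then $BC\simeq BM$ for a finite monoid $M$. If $C$ is aperiodic, so is $M$.*

*Proof.* For arrows $f:a\to b$ and $g:c\to d$, put
$$f\cdot g=\begin{cases}fg&\text{if }a=d,\\ fi_ar_dg&\text{if }a\ne d.\end{cases}$$
This is an associative product on the set of all arrows.

For each arrow $h$ with source $z$, identify all the arrows $hr_a$ as $a$ varies. Since $h=hr_ai_a$, these classes are disjoint, and distinct arrows with the same source are never identified. The relation is a congruence, because
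$$f\cdot(hr_a)=(f\cdot h)r_a,\qquad(hr_a)\cdot g=hr_dg.$$
Let $M$ be the quotient semigroup with an identity adjoined. If $f$ is not an endomorphism, then $f\cdot f\cdot f=f\cdot f$. This proves the claim about aperiodicity.

Let $e_a\in M$ be the class of $1_a$. Let $D$ be the category whose objects are $1$ and the idempotents $e_a$, with $D(e,e')=e'Me$. Since $e_bMe_a\cong C(a,b)$, both $M$ and $C$ are full subcategories of $D$. We apply Quillen's Theorem A [Q] to both inclusions.

Every object $e$ of $D$ is a retract of $1$. So $M\downarrow e$ is a retract of $M\downarrow1$, which has a terminal object. Hence $BM\simeq BD$. (This step is also used in [BB].)

Each category $e_a\downarrow C$ has an initial object. The category $1\downarrow C$ is the category of elements of $b\mapsto e_bM$. This functor is the union of the representables $C(a,-)$, any two of which meet exactly in one common copy of $C(z,-)$. So $B(1\downarrow C)$ is a union of contractible complexes glued along a common contractible subcomplex, and is contractible. Hence $BC\simeq BD$. ∎

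We will use the following standard formula. Let $C\subseteq D$ be a subcategory. As $x\in D$ varies, the chains on $C\downarrow x$ form a complex of free left $\mathbb ZD$-modules. Applying $\mathbb Z\otimes^{\mathbb L}_{\mathbb ZD}-$ to its augmentation gives the map $H_*(C)\to H_*(D)$. Suppose all the categories $C\downarrow x$ are nonempty and have reduced homology only in degree $k$. Put $W(x)=\widetilde H_k(C\downarrow x)$. Then
$$H_n(D,C)\cong\operatorname{Tor}^{\mathbb ZD}_{n-k-1}(\mathbb Z,W).\tag{3.1}$$

**Lemma 3.2.** *Every nonempty finite category $C$ embeds in a finite rooted category $D$ such that $H_2(D,C)$ is free abelian and $H_n(D,C)=0$ for $n\ge3$.*

*Proof.* Let $O$ be the set of objects of $C$. Put $I=\coprod_{a\in O}C(a,-)$ and $J=\coprod_{b\in O}C(-,b)$. Adjoin an object $z$, and set
$$D(z,z)=\{1\},\quad D(z,b)=I(b),\quad D(a,z)=J(a),\quad D(a,b)=C(a,b)\sqcup\bigl(I(b)\times J(a)\bigr).$$
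The pair $(i,j)$ is the composite $ij$ through $z$. Composition is determined by the actions of $C$ on $I$ and $J$, and by the rule $ji=1_z$.

Each presheaf $D(-,x)|_C$ is a disjoint union of representables. So the components of $C\downarrow x$ are contractible, and (3.1) applies with $k=0$. The components are indexed by $D(z,x)\times O$, together with one more component $*_x$ when $x\in C$.

Put $P=\mathbb ZD(z,-)$. The module $W$ contains the free submodule $P\otimes\ker(\mathbb ZO\to\mathbb Z)$. The quotient $W'$ vanishes at $z$, and at $b\in C$ it has basis $\{i-*_b:i\in I(b)\}$. Thus $W'$ is $\mathbb ZI$ extended by zero, and there is a free resolution
$$0\to\bigoplus_{a\in O}P\otimes\mathbb ZJ(a)\to\bigoplus_{a\in O}\mathbb ZD(a,-)\to W'\to0.$$
So $\operatorname{pd}W\le1$. Hence $\operatorname{Tor}_1(\mathbb Z,W)$ is a subgroup of a free abelian group, and the higher Tor groups vanish. ∎

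**Lemma 3.3.** *Let $C$ be finite and rooted, and let $\xi$ generate an infinite cyclic direct summand of $H_2(C)$. Then $C$ embeds in a finite rooted category $D$ such that the inclusion induces $H_2(C)/\langle\xi\rangle\cong H_2(D)$ and isomorphisms in all other degrees.*

*Proof.* Let $\mathcal I$ and $\mathcal J$ be the kernels of the augmentations $\mathbb ZC(z,-)\to\mathbb Z$ and $\mathbb ZC(-,z)\to\mathbb Z$. Both augmentations are onto, and $\mathcal I(z)=0$. Dimension shifting twice gives
$$H_2(C)\cong\operatorname{Tor}_1(\mathbb Z,\mathcal I)\cong\mathcal J\otimes_{\mathbb ZC}\mathcal I,$$
naturally for functors that preserve the root. We may therefore write
$$\xi=\sum_{k\in\mathbb Z/t}(j_k-j_k')\otimes(i_k-i_k'),$$
with $t\geq1$, arrows $j_k,j_k':a_k\to z$, and arrows $i_k\ne i_k':z\to a_k$.

Form a presheaf $E$ from $\coprod_kC(-,a_k)$ by identifying $i_k'r$ in the $k$-th term with $i_{k+1}r$ in the next, for every arrow $r$ with target $z$. The two maps $C(-,z)\to C(-,a_k)$ given by $i_k$ and $i_k'$ are injective. Their images are disjoint, as one sees by precomposing with an arrow out of $z$. The nerve of the category of elements of $E$ is thus a cyclic chain of contractible complexes, glued along disjoint contractible subcomplexes. It is homotopy equivalent to $S^1$.

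The arrows $j_k$ define a natural map $p:E\to C(-,z)$. Likewise the $j_k'$ define $p'$. Adjoin to $C$ an object $v$, keeping $C$ full, and set $D(a,v)=E(a)$ for $a\in C$. For any $x\in D$, the nonidentity arrows $v\to x$ are distinct formal symbols $hp$ and $hp'$, with $h\in D(z,x)$. Composition is given by the presheaf structure of $E$, by
$$g\circ(hp)=(gh)p,\qquad(hp)\circ y=h\circ p(y)\quad(y\in E(a)),$$
and by the same rules for $p'$. Associativity follows from the naturality of $p$ and $p'$. The category $D$ is finite and rooted at $z$.

Formula (3.1) applies with $k=1$, where $W(v)=\mathbb Z$ and $W$ vanishes on $C$. The resolution
$$0\to\mathbb ZD(z,-)^2\to\mathbb ZD(v,-)\to W\to0$$
shows that $H_*(D,C)$ is $\mathbb Z$, concentrated in degree $3$.

Let $g_k\in E(a_k)$ be the class of the identity in the $k$-th term. The image of $\xi$ in $H_2(D)$ is
$$(p-p')\otimes\sum_k(g_ki_k-g_ki_k').$$
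This is zero, since $g_ki_k'=g_{k+1}i_{k+1}$. So $\xi$ is a multiple of the boundary of a generator of $H_3(D,C)$. As $\xi$ generates an infinite cyclic summand, that boundary is $\pm\xi$. The long exact sequence of the pair finishes the proof. ∎

**Proof of Theorem C.** Embed $C$ in a rooted category $D_0$ by Lemma 3.2. Since $H_1(C)=0$, we have $H_2(D_0)\cong H_2(C)\oplus\mathbb Z^r$, and the other homology groups are unchanged. Apply Lemma 3.3 successively to a basis of $\mathbb Z^r$. The result is a homology isomorphism from $C$ to a finite rooted category. Both classifying spaces are simply connected, so it is a homotopy equivalence. Now apply Lemma 3.1.

Each nonidentity endomorphism added in Lemmas 3.2 and 3.3 factors through $z$, and is therefore idempotent. So aperiodicity is preserved. All the steps are effective, since finding the classes $\xi$ and their expressions is finite linear algebra over $\mathbb Z$. ∎

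## 4. Simulating computations

### 4.1. Finitary maps

A *model* of a pointed space $X$ is a finite aperiodic category $C$ with a base object, together with a pointed homotopy equivalence $BC\simeq X$. A map between spaces with chosen models is **finitary** if it is homotopic to a composite of maps $BF$ and of inverses of those $BF$ that are equivalences. Here $F$ ranges over pointed functors between finite aperiodic categories.

By Thomason's theorem [T], the homotopy colimit of a diagram of classifying spaces is naturally equivalent to the classifying space of the Grothendieck construction. This construction preserves finiteness and aperiodicity when the index category is finite and has no nonidentity endomorphisms. Coning off the copy of the index category gives pointed homotopy colimits.

In particular, we have functorial models for wedges, suspensions and mapping cones. The fold, reflection and connecting maps are finitary. So is the pinch map, as one sees by subdividing $*\leftarrow C\to*$ into $*\leftarrow C\to C\leftarrow C\to*$. We use two consequences.

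**(F1)** Integer linear combinations of suspensions of finitary maps $X\to Y$ are finitary.

**(F2)** The mapping cone of a finitary map has a model.

To see (F2), replace each span $C\xleftarrow{\simeq}D\to E$ in a zigzag by the cospan into its homotopy pushout. Up to free homotopy, this reduces the zigzag to the form $C\to E'\xleftarrow{\simeq}E$. Take the cone of the first functor.

### 4.2. Regular languages

Let $G$ be a finite directed multigraph with a vertex $s$ that has no incoming edges, and a vertex $t\ne s$ that has no outgoing edges. Call the other vertices *inner*. Assume that there is an inner vertex and that no edge joins $s$ to $t$.

Define a category $C(G)$ whose objects are the vertices. Its nonidentity arrows are the edges of $G$, together with one *zero arrow* $0_{uv}:u\to v$ for each $u\ne t$ and $v\ne s$. Any composite of two nonidentity arrows is a zero arrow. This category is finite and aperiodic. Its base object is $s$.

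**Lemma 4.1.** *There is a homotopy equivalence*
$$BC(G)\to\bigvee_\pi S^{|\pi|},$$
*where $\pi$ runs over the edge paths from $s$ to $t$. It is natural for graph maps that preserve $s$, $t$ and the class of inner vertices.*

*Proof.* The cells of $BC(G)$ are the strings of composable nonidentity arrows. An edge path from $s$ to $t$ is never a proper face of a cell. So the other cells form a subcomplex $D(G)$, and the quotient by $D(G)$ is the stated wedge, naturally in $G$. We show that $D(G)$ is contractible.

The zero arrows and identities form a subcategory with initial object $s$. Its nerve $D_0\subseteq D(G)$ is contractible. Every edge of $G$ has an inner endpoint, so it lies on a triangle of $D(G)$ whose other two sides are zero arrows. Hence $D(G)$ is simply connected.

Filter the cellular chains of $(BC(G),D_0)$ by the number of edges of $G$ in a string. In the associated graded complex, the only surviving faces merge two adjacent zero arrows or delete a zero arrow at an end. The summand with a given sequence of edges $e_1,\dots,e_k$ is, up to a shift, a tensor product of complexes, one for each of the $k+1$ gaps.

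* In an interior gap, the nonempty strings of zero arrows correspond to finite, possibly empty, sequences of inner vertices. The differential is the alternating sum of deletions, and prepending a fixed inner vertex contracts this complex. The empty string contributes an additional summand $\mathbb Z$ exactly when the two edges are composable.
* The initial gap contributes $\mathbb Z$ if $e_1$ starts at $s$. Otherwise its basis consists of the possibly empty sequences of vertices that are all inner, except that the first may be $s$. This complex is contracted by prepending $s$ to the sequences that do not already start with it.
* The final gap is dual to the initial gap.

So the associated graded complex is the direct sum of the span of the edge paths from $s$ to $t$ and an acyclic complex spanned by the remaining strings. Thus $H_*(D(G),D_0)=0$, and $D(G)$ is contractible. ∎

All languages below consist of nonempty words over finite alphabets. For a language $L$, put
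$$T(L)=\bigvee_{w\in L}S^{|w|+2},$$
and write $[w]$ for the homology class of the sphere indexed by $w$.

Suppose $L$ is accepted by a finite deterministic automaton, whose transitions may be partial. Take its transition graph. Add an edge from a new vertex $s$ to the initial state, and an edge from each accepting state to a new vertex $t$. Lemma 4.1 then gives a model of $T(L)$.

We read a tuple of words of equal length as a word over the product alphabet. A relation on such tuples is *automatic* if it is regular in this sense. Automatic relations are closed under Boolean operations and projections [KN].

An **automatic complex** is an ordered simplicial complex $K$ of dimension at most $2$ with the following properties. Its vertices are words, the vertices of each simplex have equal length, and the set of $k$-simplices is an automatic relation for each $k$. Let $K_n$ be the part of $K$ on words of length $n$. For a pair $K'\subseteq K$ of automatic complexes, put
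$$T(K,K')=\bigvee_n\Sigma^{n+2}(K_n/K_n'),$$
where $K_n/\varnothing=(K_n)_+$. Write $T(K)=T(K,\varnothing)$.

**Lemma 4.2.** *The spaces $T(K,K')$ have models for which the following maps are finitary: maps induced by inclusions of automatic pairs, maps induced by letter-to-letter maps of regular languages, and the connecting maps $T(K,K')\to\Sigma T(K')$.*

*Proof.* Consider a finite diagram of alphabets, with regular languages $L_i$ preserved by the induced letter-to-letter maps. Choose an automaton $\mathcal A_i$ for each $L_i$. Replace it by the product, over all arrows $\alpha:i\to j$, of the pullbacks $\alpha^*\mathcal A_j$. A state of the product accepts when all its coordinates do. This automaton still accepts $L_i$, and the coordinate projections make the choice strictly functorial. By Lemma 4.1, the diagram $i\mapsto T(L_i)$ is modelled by a diagram of finite aperiodic categories.

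Any two functorial choices receive maps from their product, so the resulting models are identified by finitary equivalences. A map of diagrams lifts to the automata once the source automata are multiplied by the pullbacks of the target automata.

Apply this to the languages of $0$-, $1$- and $2$-simplices of $K'$ and $K$, with their face maps and inclusions. The pointed homotopy colimits over the face maps are $T(K')$ and $T(K)$. The mapping cone is $T(K,K')$. ∎

**Lemma 4.3.** *For a regular language $L$ and a letter $\#$, there is a finitary map $\Sigma T(L)\to T(\#L)$ sending $\Sigma[w]$ to $\pm[\#w]$.*

*Proof.* Let $G$ be the graph of an automaton for $L$. Form $G'$ by adding a new source $s'$ and an edge $\varepsilon:s'\to s$. If we label the edge out of $s$ by $\#$, then $G'$ is the graph of an automaton for $\#L$.

Let $C_1\subseteq C(G')$ omit $\varepsilon$, and let $C_2\subseteq C(G')$ omit the zero arrows with target $s$. Both are subcategories containing $C(G)$, and both have initial object $s'$. This gives a finitary map
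$$\Sigma BC(G)\xleftarrow{\ \simeq\ }\operatorname{hocolim}\bigl(BC_1\leftarrow BC(G)\to BC_2\bigr)\longrightarrow BC(G').$$
Since $BC_1\subseteq D(G')$, its effect on a cycle, modulo $D(G')$ and up to sign, is to cone the cycle to $s'$ inside $BC_2$. The only terms that survive are the edge paths from $s$ to $t$, now preceded by $\varepsilon$. ∎

### 4.3. Linear-space functions

Let $U$ and $V$ be regular languages. Let $f:U\to V\cup\{\bot\}$ be computable in linear space, with $|f(x)|=|x|$ whenever $f(x)\ne\bot$. Define $T(f):T(U)\to T(V)$ by sending the sphere indexed by $x$ identically to the sphere indexed by $f(x)$, or to the base point if $f(x)=\bot$.

**Lemma 4.4.** *There is an automatic forest $F=\coprod_{x\in U}F_x$ with the following properties.*

* *Each tree of $F_x$ has one root. The roots are the pairs $(x,v)$, where $v=\bot$ or $v\in V$ has length $|x|$.*
* *$F_x$ has a distinguished nonroot vertex $\hat x$, which lies in the tree with root $(x,f(x))$.*
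* *The roots and the distinguished vertices form regular languages, and the map sending a vertex of $F_x$ to $x$ is letter-to-letter.*

*Consequently $T(f)$ is finitary.*

*Proof.* By tape compression, $f$ is computed by a deterministic one-tape machine that stays on the $|x|$ cells of its input. Its configurations are words $c$ of length $|x|$. Encode $\bot$ as $\bot^{|x|}$. The following functions are automatic:

* the initial configuration $x\mapsto c_x$;
* the next configuration $c\mapsto c^+$, where $c^+=c$ if no move is possible;
* the output $\operatorname{out}(c)$, which is the word on the output track if that word lies in $V$, and $\bot$ otherwise.

Choose $b\ge2$ so that the machine halts within $b^{|x|}-1$ steps on every input $x$. The nonroot vertices of $F_x$ are all triples $(x,c,k)$, where $0\le k<b^{|x|}$ is written with $|x|$ digits in base $b$. The edges are
$$(x,c,k)\to(x,c^+,k+1)\quad\text{for }k<b^{|x|}-1,\qquad(x,c,b^{|x|}-1)\to(x,\operatorname{out}(c)).$$
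Adding $1$ is automatic, so $F$ is automatic. Each nonroot vertex has exactly one outgoing edge, and the counter increases along edges. So $F$ is a forest with the stated roots. Put $\hat x=(x,c_x,0)$.

Projection to $x$ identifies the language of distinguished vertices with $U$. The map $T(f)$ is the composite
$$T(U)\to T(F)\xleftarrow{\simeq}T(\text{roots})\to T(V\cup\bot^+,\bot^+)\xleftarrow{\simeq}T(V),$$
which is finitary by Lemma 4.2. ∎

### 4.4. Linear-space languages

The Euler characteristics $\chi(K_n)$ of an automatic complex satisfy a linear recurrence. To obtain general Betti numbers, we must therefore cancel cells belonging to words of different lengths. We do this by an Eilenberg swindle.

**Proposition 4.5.** *If $E\subseteq\Lambda^+$ is decidable in linear space, then $\Sigma T(E)$ has a model.*

*Proof.* Take a new letter $\#$, and put $U=\#^*\Lambda^+$. Define
$$S=\{\#^kw:w\in E,\ k\text{ odd}\}\cup\{\#^kw:w\in\Lambda^+\setminus E,\ k\text{ even}\}.$$
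Then $S$ is decidable in linear space, and
$$U=E\sqcup S\sqcup\#S.\tag{4.1}$$

Apply Lemma 4.4 to the characteristic function of $S$, with $V=\top^+$. Each $F_x$ consists of two trees, whose roots we call $\top$ and $\bot$. The vertex $\hat x$ lies in the tree of $\top$ exactly when $x\in S$.

Give $F_x\times F_x$ the standard product triangulation determined by the edge directions. Its diagonal $\Delta_x$ is a subcomplex. Put
$$P_x=F_x\times F_x,\qquad P_x'=(\top\times F_x)\cup(F_x\times\bot),$$
$$K_x=(F_x\times\hat x)\cup\Delta_x,\qquad K_x'=\{(\top,\hat x),(\top,\top),(\bot,\bot)\}.$$
Taking unions over $x\in U$ gives automatic pairs $(K,K')\subseteq(P,P')$.

The graph $K_x$ consists of two copies of $F_x$, which meet only at $(\hat x,\hat x)$. The image of $\Delta_x$ in $K_x/K_x'$ is a tree, so
$$K_x/K_x'\simeq F_x/\{\top,\hat x\}.$$
If $x\notin S$, this space is contractible. If $x\in S$, it is equivalent to $S^0\vee S^1$. In that case $H_*(K_x,K_x')$ has the following basis:

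* the class $a_x$ of the vertex $(\bot,\hat x)$;
* the class $b_x$ of the path that runs along the diagonal from $(\top,\top)$ to $(\hat x,\hat x)$, and then along $F_x\times\hat x$ to $(\top,\hat x)$.

We use the same names for the resulting basis of $\widetilde H_*T(K,K')$.

Next, $P_x/P_x'=(F_x/\top)\wedge(F_x/\bot)\simeq S^0$, and the component away from the base point contains $(\bot,\top)$. These vertices give a finitary equivalence $T(U)\to T(P,P')$. Inverting it, we obtain a finitary map
$$\alpha:T(K,K')\to T(P,P')\simeq T(U).$$
For $x\in S$, the vertex $(\bot,\hat x)$ is connected to $(\bot,\top)$ in $P_x$. So $\alpha_*a_x=[x]$. Also $\alpha_*b_x=0$, since $H_1(P_x,P'_x)=0$.

Define a second finitary map
$$\beta:T(K,K')\to\Sigma T(K')\to\Sigma T(U)\to T(\#U)\to T(U).$$
The first arrow is the connecting map. The second sends the sphere of $(\top,\hat x)$ to the sphere of $x$ and collapses the other spheres. The third comes from Lemma 4.3, and the fourth is the inclusion. Then $\beta_*a_x=0$ and $\beta_*b_x=\pm[\#x]$.

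By (F1), the map $\gamma=\Sigma\alpha+\Sigma\beta$ is finitary. It is injective on reduced homology, and its image is spanned by the classes indexed by $S\sqcup\#S$. By (4.1), the composite
$$\Sigma T(E)\to\Sigma T(U)\to\operatorname{Cone}(\gamma)$$
is a homology isomorphism of simply connected complexes, and hence an equivalence. The cone has a model by (F2). ∎

### 4.5. Proof of Theorem B

(1) A halting computation in space $O(n)$ takes time $2^{O(n)}$. So the description of $A_n$ has length $2^{O(n)}$. Any specified symbol of it can be recomputed in space $O(n)$. We may assume that the entries have no leading zeros.

Choose an alphabet $\Lambda$ so large that, for every $n\ge4$, the description has at most $|\Lambda|^{n-3}$ symbols. Pad it with blanks, and index its positions lexicographically by $\Lambda^{n-3}$. Put $U=\Lambda^+$. The $n$-spheres of $\Sigma T(U)$ then correspond to the positions in the description of $A_n$.

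*The free part.* Let $E\subseteq U$ be the set of positions occupied by an entry $m_i=0$. It is decidable in linear space. By Proposition 4.5, the space
$$\Sigma T(E)=\bigvee_{n\ge4}\mathsf M(A_n/\operatorname{Tors}A_n,\,n)$$
has a model.

*The torsion part.* Define a length-preserving endomorphism $\theta$ of $\mathbb ZU$ as follows. Suppose a positive entry $m$ has binary digits $\epsilon_0\epsilon_1\cdots\epsilon_k$, with $\epsilon_0=1$, at positions $x_0,\dots,x_k$. Put
$$\theta(x_0)=x_k,\qquad\theta(x_i)=2x_{i-1}+\epsilon_ix_0-x_i\quad(1\le i\le k).$$
At all other positions put $\theta(x)=x$.

In the cokernel, the relations with $i\ge1$ express every $x_i$ as a multiple of $x_0$ and give $x_k=mx_0$. So the cokernel of this block is $\mathbb Z/m$. The block is square and its cokernel is finite, so it is injective.

We can write $\theta=2f_1+f_2-f_3$, where the $f_j:U\to U\cup\{\bot\}$ are length-preserving functions computable in linear space, and $\bot$ is read as $0$. By Lemma 4.4, (F1) and (F2), the cone of
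$$2\,\Sigma T(f_1)+\Sigma T(f_2)-\Sigma T(f_3)$$
has a model. This map is a wedge, over $n\geq4$, of self-maps of wedges of $n$-spheres. Its cone is therefore $\bigvee_{n\ge4}\mathsf M(\operatorname{Tors}A_n,n)$.

Finally, $\mathsf M(A_2,2)\vee\mathsf M(A_3,3)$ is a finite complex, so it is modelled by a finite poset. Take the wedge of the three models and apply Theorem C.

(2) The bar complex has $|M|^n$ generators in degree $n$, and its differentials can be written down in time $2^{O(n)}$. Smith normal forms of integer matrices are computable in polynomial time [KB]. ∎

If $\mathrm{LOGSPACE}=\mathrm P$, then padding the input to length $2^{O(n)}$ shows that each symbol of the description in (2) is computable in space $O(n)$. This justifies the remark after Theorem B.

## 5. Proof of Corollary E

(1) Given a Turing machine, put $A_n=\mathbb Z$ if $n\ge4$ and the machine halts on the empty tape within $n$ steps. Otherwise put $A_n=0$. This sequence is computable in linear space, with an explicit space bound. Every construction in Sections 3 and 4 is effective given such a bound, so we can compute the monoid $M$ of Theorem B from the machine.

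If the machine never halts, $BM$ is contractible. If it halts, $BM$ has nonzero homology in infinitely many degrees. An algorithm for any of the three properties would therefore solve the halting problem.

(2) The groups $H_n(M)$ are computable, so their torsion primes are recursively enumerable. Conversely, given a machine that enumerates a set of primes, let $A_n$ be the direct sum of the groups $\mathbb Z/p$ over the primes printed in its first $n$ steps. Apply Theorem B.

(3) Suppose $f(n)$ is computable in space $O(n^k)$. Put $A_{n^k}=\mathbb Z^{f(n)}$, and let all the other groups be zero. This sequence is computable in linear space, so Theorem B applies.

Conversely, the differentials of the bar complex at degree $n^k$ are matrices of size $N=2^{O(n^k)}$. Their entries have size $O(n^k)$ and are computable in space $O(n^k)$. Rank over $\mathbb Q$ lies in uniform $\mathrm{NC}^2$ [Mu], so it can be computed in space $O(\log^2N)=O(n^{2k})$.

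(4) Choose embeddings $S^1\subseteq G\subseteq U(N)$. Some Chern class $c_j$ with $j\ge1$ restricts to $ax^j\in H^*(BS^1)=\mathbb Z[x]$, with $a\ne0$. For each odd prime $p\nmid a$, we have $P^jc_j=c_j^p\ne0$ in $H^*(BG;\mathbb F_p)$.

Suppose $\Sigma^rBG\simeq BC$ with $C$ finite and $r\geq0$. Then $\Sigma^{r+1}BG$ is simply connected and is also the classifying space of a finite category. By Theorem C, it is equivalent to $BM$ for a finite monoid $M$. Reduced powers commute with suspension, so this contradicts Theorem A. ∎
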